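\documentclass[12pt, oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath, amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\Tr}{\operatorname{Tr}}

\title{On Furstenberg sets in all dimensions over finite fields of fixed degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $q=p^N$ with $N$ fixed. In every dimension $n$ we prove a lower bound for subsets of $\F_q^n$ that have $q^\beta$ points on a line in each direction. The exponent is determined by the subfields of $\F_q$. It is optimal for all $n$ and all $\beta$ when $N$ is a power of two, and for general $N$ under a parity condition. Over $\F_p$ it is the exponent conjectured by Zhang. Over $\F_{p^2}$ it jumps by $\frac{n-1}{4}$ as $\beta$ passes $\frac12$. At $\beta=\frac12$ it exceeds $\frac n2$ by at least $\frac{n-1}{6}$ whenever $q$ is not a square. The main tools are interpolation in the Galois conjugates of the points and lines, and a higher rank form of the linear Kneser theorem.
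\end{abstract}
\maketitle

\section{Introduction}

Dvir \cite{Dvir} proved that a subset of $\F_q^n$ containing a line in every direction has $\gtrsim_n q^n$ points. The Furstenberg set problem, posed over $\mathbb{R}$ by Wolff \cite{Wolff}, asks what remains true if only a part of each line is kept. Let $n\ge2$ and $0<\beta\le1$. We call $S\subseteq\F_q^n$ a \emph{$\beta$-Furstenberg set} if every direction has a line containing at least $q^\beta$ points of $S$.

\begin{prob}\label{prob}
Fix $N\ge1$ and let $q=p^N$, where $p$ is prime. Determine
\[
\alpha(n,N,\beta)=\liminf_{p\to\infty}\ \log_q\min\{|S|: S\subseteq\F_q^n\text{ is a $\beta$-Furstenberg set}\}.
\]
\end{prob}

Counting pairs of points gives $\alpha\ge\beta+\frac{n-1}2$, and Dvir's method gives $\alpha\ge n\beta$. Both bounds equal $\frac n2$ at the critical value $\beta=\frac12$, where they are attained if $q$ is a square. Zhang showed that prime fields behave differently.

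\begin{thm}[{\cite[Theorem 1.4]{Zhang}}]\label{zhangthm}
$\alpha(n,1,\frac12)\ge\frac n2+\Omega(\frac1{n^2})$.
\end{thm}

He also proved that $\alpha(n,1,\beta)\le\frac{n-1}2+\frac{n+1}2\beta$, and conjectured that his examples are extremal \cite[Conjecture 2.10]{Zhang}. For $n=2$ this follows from the Szemer\'edi--Trotter theorem over $\F_p$, proved recently by Lewko \cite{Lewko} and by Miao and Xie \cite{MX}. The case $n=3$ is due to Pham, Shen, Tran and Xue \cite[Theorem 9.2]{PSTX}. Gan's reduction from higher dimensions to the plane \cite{Gan} concerns families with no condition on their directions, and does not give the conjecture for $n\ge4$.

For $N\ge2$ the closest work is the planar incidence theorem of Yu \cite{Yu}, which is tight over algebraically closed fields. It applies to Problem \ref{prob} after a generic projection, but the resulting gain over the easy exponents does not grow with $n$.

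We treat all $n$, $N$ and $\beta$. Put $\gamma=\beta$ if $\beta>1-\frac1N$, and otherwise put
\begin{equation}\label{gamma}
\gamma=\min\Big\{\frac{\lceil M\beta\rceil-1}{M}:\ M\mid N,\ \ \beta\le1-\frac1M\Big\}.
\end{equation}
The divisor $M$ corresponds to the subfield of order $q^{1/M}$.

\begin{thm}[Main Theorem]\label{main}
Let $q=p^N$, $n\ge2$, $0<\beta\le1$ and $\varepsilon>0$. Every $\beta$-Furstenberg set $S\subseteq\F_q^n$ satisfies
\[
|S|\gtrsim_{n,N,\beta,\varepsilon}\ q^{\,\beta+\frac{n-1}{2}(1+\gamma)-\varepsilon}.
\]
\end{thm}

\begin{thm}\label{sharp}
We have $\alpha(n,N,\beta)=\beta+\frac{n-1}2(1+\gamma)$ in each of the following cases:

(i) $\beta>1-\frac1N$;

(ii) the minimum in \eqref{gamma} is attained at an $M$ with $M-\lceil M\beta\rceil$ odd;

(iii) $\gamma=0$ and $n$ is odd.

\noindent In all other cases $\alpha(n,N,\beta)$ exceeds this value by at most $\frac{n-1}{2M}$, where $M$ attains the minimum.
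\end{thm}

This solves Problem \ref{prob} when $N$ is a power of two. Indeed, if $1-2^{-i}<\beta\le1-2^{-i-1}$ and $2^i<N$, the minimum is attained at $M=2^{i+1}$, and $M-\lceil M\beta\rceil=1$.

\begin{cor}
Let $N=2^e$ with $e\ge0$. For every $n\ge2$,
\[
\alpha(n,N,\beta)=\begin{cases}
\beta+(n-1)(1-2^{-i-1}) & \text{if } 1-2^{-i}<\beta\le1-2^{-i-1},\ 0\le i<e,\\[2pt]
\frac{n-1}2+\frac{n+1}2\beta & \text{if } 1-2^{-e}<\beta\le1.
\end{cases}
\]
\end{cor}

The case $e=0$ is Zhang's conjecture in every dimension, up to a factor $p^\varepsilon$. For $e=1$ the exponent is discontinuous. Pair counting is optimal up to $\beta=\frac12$, and the prime field exponent takes over immediately afterwards. At the critical value we get the following improvement of Theorem \ref{zhangthm}.

\begin{cor}
We have $\alpha(n,1,\frac12)=\frac{3n-1}4$. If $N>1$ is odd and $M$ is its least prime factor, then
\[
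\alpha(n,N,\tfrac12)\ \ge\ \frac{3n-1}4-\frac{n-1}{4M}\ \ge\ \frac n2+\frac{n-1}6,
\]
and the first inequality is an equality if $M\equiv3\pmod4$.
\end{cor}

The two ranges of $\beta$ need different proofs. For $\beta\le1-\frac1N$ we interpolate with a polynomial in some Galois conjugates of the point and the remaining conjugates of the line. Either this limits the number of lines through a typical point, or it gives an $\F_p$-linear relation among them. A higher rank form of Kneser's theorem lets us choose the variables so that no such relation exists, and this is where the subfields enter. For $\beta>1-\frac1N$ we describe the lines by transversal equations of nearly optimal degrees, and show that half of them stay transversal on the lines through a typical point.

Giving the direction its own degree bound, and differentiating along the lines, are ideas of \cite{Lewko} and \cite{MX}. Orders of vanishing and Wronskians were used in three dimensions in \cite{PSTX}.

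Implied constants may depend on $n,N,\beta,\varepsilon$, except that those in $O(\varepsilon)$ do not depend on $\varepsilon$. We may therefore assume that $p$ is large. We write $X\lessapprox Y$ for $X\lesssim(\log q)^{O(1)}Y$. Throughout,
\[
d=n-1,\qquad k=\lceil q^\beta\rceil,\qquad \K=\overline{\F}_p,
\]
points are written $x=(t,y)\in\F_q\times\F_q^d$, and $\Tr$ is the trace from $\F_q$ to $\F_p$. We use B\'ezout's theorem in this form: the number of common zeros of $h$ polynomials in $h$ variables at which the Jacobian is invertible is at most the product of the degrees.

\section{Upper bounds for $\F_q$}

The examples follow the pattern of those in \cite{Wolff} and \cite[Section 2]{Zhang}.

\begin{lem}\label{construct}
Let $U,V\subseteq\F_q^d$, let $T\subseteq\F_q$ have $k$ elements, and let $\theta\in\F_q\setminus T$. If $|U+\theta V|\gtrsim q^d$, there is a $\beta$-Furstenberg set of size $\lessapprox\sum_{t\in T}|U+tV|$.
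\end{lem}

\begin{proof}
Take the points $(1,u+tv)/(t-\theta)$ with $t\in T$, $u\in U$, $v\in V$. With $s=1/(t-\theta)$ such a point is $(s,v+s(u+\theta v))$. So each pair $(u,v)$ gives $k$ points on a line with direction $(1,u+\theta v)$, and a positive proportion of all directions occur. With positive probability, the images of this set under $O(\log q)$ random elements of $GL_n(\F_q)$ account for every direction.
\end{proof}

We also need an observation. Let $\F_{q_0}$ be a proper subfield, let $\theta\notin\F_{q_0}$, and let $V_1\subseteq\F_q^d$ satisfy $|V_1|\sim|V_1-V_1|\sim q^{d/2}$. Then
\begin{equation}\label{random}
|gV_1+\theta gV_1|\gtrsim q^d\quad\text{for some $\F_{q_0}$-linear automorphism $g$ of $\F_q^d$.}
\end{equation}
Indeed, for $(u,u')\ne(0,0)$ and random $g$, the event $gu+\theta gu'=0$ has probability $O(q^{-d})$. So for some $g$ this equation has $O(1)$ solutions with $u,u'\in V_1-V_1$.

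\begin{proof}[Proof of Theorem \ref{sharp}, assuming Theorem \ref{main}]
Only the upper bounds are needed.

(i) We may assume $\beta<1$. Let $m=k/p^{N-1}$, $h=\lceil\sqrt p\rceil$ and $\Delta=\{0,\dots,h-1\}\subseteq\F_p$. Take $V=\Delta^d$, $U=(\Tr^{-1}\Delta)^d$, and $\theta$ with $\Tr\theta=h$. Then $U+\theta V=\F_q^d$. The fractions with numerator and denominator in $[1,C\sqrt m]$ give at least $2m$ elements of $\F_p$, for a suitable constant $C$. Choose $T$ among the $t\ne\theta$ whose trace is such a fraction. For $t\in T$ we have $|\Delta+(\Tr t)\Delta|\lesssim\sqrt{pm}$, so
\[
|U+tV|\lesssim(p^{N-1}\sqrt{pm})^d=(qk)^{d/2}.
\]

(ii) Let $q=q_0^M$ and $i=\lceil M\beta\rceil$, and write $M=2\rho+i-1$ with $\rho\ge1$. Let $\F_q=\F_{q_0}(\omega)$, and let $Z_h$ be the $\F_{q_0}$-span of $1,\omega,\dots,\omega^{h-1}$. Take
\[
T\subseteq Z_i,\qquad V=Z_\rho^d,\qquad U=Z_{\rho+i-1}^d,\qquad\theta=\omega^{\rho+i-1}.
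\]
Then $U+\theta V=\F_q^d$, while for $t\in T$ the set $U+tV=U$ has $q^{\frac d2(1+\frac{i-1}M)}$ elements.

If $M-\lceil M\beta\rceil$ is even, it is at least $2$, and the same construction works with $i=\lceil M\beta\rceil+1$. This proves the last assertion of the theorem.

(iii) There is a proper subfield with $k\le q_0$. Take $T\subseteq\F_{q_0}$, and take $U=V=gV_1$ as in \eqref{random}, where $V_1$ is an $\F_{q_0}$-subspace of size $q^{d/2}$.
\end{proof}

Some restriction in Theorem \ref{sharp} is necessary, as the next consequence of Yu's theorem shows. Together with Theorem \ref{sharp} it solves Problem \ref{prob} for $N=3$.

\begin{prop}
If $N\ge3$, $N(n-1)$ is odd and $\beta\le\frac1N$, then $\alpha(n,N,\beta)=\frac{n-1}2+\frac32\beta$.
\end{prop}

\begin{proof}
Write $q^d=p^{2h+1}$, so that $h\ge1$. For the upper bound, identify $\F_q^d$ with $\F_p^{2h+1}$, and apply \eqref{random} with $q_0=p$ and $V_1=\F_p^h\times\Delta\times\{0\}^h$, where $\Delta$ is as above. Let $U=V=gV_1$, and let $T\subseteq\F_p$ consist of fractions with numerator and denominator $O(\sqrt k)$. Then $|U+tV|\lesssim q^{d/2}k^{1/2}$ for $t\in T$.

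By \cite[Theorem 1.2]{Yu}, $m\le q^d$ points and $q^d=p^{2h+1}$ lines in $\K^2$ have $O(p^hm+q^d+(mq^d)^{2/3})$ incidences. Project a $\beta$-Furstenberg set $S$ and $q^d$ of its lines generically to $\K^2$. If $|S|\le q^d$, we get $|S|\gtrsim q^{d/2}k^{3/2}$, because $k\le p$. If $|S|>q^d$, this bound is trivial.
\end{proof}

\section{Proof of the main theorem for $\beta\le1-\frac1N$}

In this section and the next, $S$ is a $\beta$-Furstenberg set. For each $v\in\F_q^d$ choose a line $\ell=\{(t,a+tv)\}$ together with $k$ points of $S$ on it. We identify $\ell$ with $(a,v)$ and call $v$ its direction. Let $I$ be the set of the $kq^d$ chosen incidences $(x,\ell)$. The \emph{pencil} at $x$ of a subset of $I$ is the set of its incidences with point $x$. We identify a pencil with its set of directions.

The first lemma holds for all $\beta$. It is a determinant version of the method of multiplicities \cite{DKSS}.

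\begin{lem}\label{separate}
There is $I_0\subseteq I$ with $|I_0|\ge|I|/2$ such that every $\K$-valued function on a pencil of $I_0$ is given by a polynomial in $v$ of degree at most $E_0=\lfloor dq/k\rfloor$.
\end{lem}

\begin{proof}
Consider the square matrix $((a+tv)^\kappa)$, with rows indexed by the lines and columns by $\kappa\in\{0,\dots,q-1\}^d$. Its determinant is a polynomial in $t$ of degree at most $dq^{d+1}/2$, with leading coefficient $\det(v^\kappa)\ne0$.

Let the pencil of $I$ at $x=(t_0,y_0)$ have $r_x$ elements, and let the polynomials of degree at most $E_0$ have rank $h_x$ on it. In the corresponding rows $a+tv=y_0+(t-t_0)v$. So constant row operations make $r_x-h_x$ of these rows divisible by $(t-t_0)^{E_0+1}$. Different points with the same $t_0$ use disjoint rows. Hence $(E_0+1)\sum_x(r_x-h_x)\le dq^{d+1}/2$, and $\sum_xh_x\ge|I|/2$. In each pencil keep $h_x$ directions that impose independent conditions.
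\end{proof}

For the rest of this section $\beta\le1-\frac1N$. Put
\[
j=\lceil N\beta\rceil,\qquad b=N\gamma,\qquad r_0=(q/p^b)^{d/2},
\]
and let $B=\{0,\dots,b-1\}$ and $A=\{b,\dots,N-1\}$. Here $b$ is an integer with $0\le b\le j-1$, and $k/p^{j-1}$ is at least a fixed positive power of $p$. Our goal is $|I|/|S|\lessapprox r_0$.

For a scalar or vector $u$ over $\F_q$, let $u_\sigma=u^{p^\sigma}$, taken coordinatewise. The map $u\mapsto(u_\sigma)_{0\le\sigma<N}$ identifies $\F_q^d\otimes_{\F_p}\K$ with a sum of $N$ \emph{blocks} $\K^d$. In the same way $U\otimes_{\F_p}\K=\bigoplus_\sigma U_\sigma$ for every $\F_q$-space $U$, and $\F_q$-linear maps act block by block. For an $\F_p$-subspace $V\subseteq U$ we write $\overline V=V\otimes_{\F_p}\K$. A set used as a subscript selects the corresponding blocks or coordinates.

We use the linear Kneser theorem of Hou, Leung and Xiang \cite{HLX}. It says that if $V,V^*$ are nonzero $\F_p$-subspaces of $\F_q$, if $W$ is the span of their products, and if $\F_{p^s}=\{\lambda:\lambda W\subseteq W\}$, then
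\begin{equation}\label{kneser}
\dim W\ge\dim V+\dim V^*-s.
\end{equation}
Our main tool is the following consequence in higher rank.

\begin{thm}\label{linear}
One can choose a basis in each block $\K^d$ with $\sigma\in A$ so that the following holds. Let $T\subseteq\F_q$ and $V,Y\subseteq\F_q^d$ be $\F_p$-subspaces with $\dim T\ge j$ and $TV\subseteq Y$. Then there is a set of coordinates $J\subseteq A\times\{1,\dots,d\}$ such that:

(a) every $\nu\in\overline V$ with $\nu_J=0$ has $\nu_A=0$;

(b) every linear form in $y_J$ and $y_B$ that vanishes on $\overline Y$ involves only $y_B$.
\end{thm}

\begin{proof}
Let $m:A\to\mathbb{Z}_{\ge0}$. Say that an $\F_p$-subspace $V$ of an $\F_q$-space $U$ is \emph{controlled by $m$} if one can choose $m(\sigma)$ linear forms on each $U_\sigma$, $\sigma\in A$, whose common kernel meets $\overline V$ only in $0$. There are two basic facts.

First, let $\pi$ be $\F_q$-linear. If $V\cap\ker\pi$ is controlled by $m'$ and $\pi V$ by $m''$, then $V$ is controlled by $m'+m''$.

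Second, a subspace of $\F_q$ of dimension $\rho$ is controlled by the indicator function of any $\rho$ consecutive elements of $A$. This is the nonvanishing of the Moore determinant: a nonzero polynomial $\sum_{i<\rho}c_iX^{p^i}$ has fewer than $p^\rho$ roots.

Let $Z=\{z\in\F_q:\Tr(zT)=0\}$. Since $\dim Z\le N-j\le|A|$, the space $Z$ is controlled by the constant $1$.

\emph{Claim.} Let $U,U^*$ be dual $\F_q$-spaces of dimension $h$. Let $V\subseteq U$ and $V^*\subseteq U^*$ be $\F_p$-subspaces that span them over $\F_q$, with $\langle V,V^*\rangle\subseteq Z$. Then $V$ and $V^*$ are controlled by functions $m$ and $m^*$ with $m+m^*\le h$.

We induct on $h$; the case $h=0$ is trivial. For $h=1$, identify both spaces with $\F_q$, apply \eqref{kneser}, and put $M=N/s$. The dimension of $W\subseteq Z$ is a positive multiple of $s$ and is at most $N(1-\beta)$. Hence $\beta\le1-\frac1M$ and $\dim W\le s(M-\lceil M\beta\rceil)$. By \eqref{gamma},
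\[
\dim V+\dim V^*\le N-s(\lceil M\beta\rceil-1)\le N-b=|A|.
\]
So we can use two disjoint intervals in $A$.

Let $h\ge2$. If $\langle\nu,\xi\rangle\ne0$ for all nonzero $\nu\in V$ and $\xi\in V^*$, then pairing with one fixed element embeds each of $V,V^*$ in $Z$. Both are then controlled by $1$, which suffices. Otherwise choose $\xi\in V^*\setminus\{0\}$ with $V'=V\cap\xi^\perp\ne0$. Let $U'$ be the $\F_q$-span of $V'$, and let $h'$ be its codimension. Then $0<h'<h$ and $V\cap U'=V'$. The induction hypothesis applies to the pair $(V',V^*|_{U'})$. By the first fact, it remains to control $V/V'\subseteq U/U'$ and $V^*\cap U'^\perp$ by functions with sum at most $h'$.

If $V^*\cap U'^\perp$ spans $U'^\perp$, use the induction hypothesis again. If not, pairing with $h'-1$ suitable elements of $V$ embeds it in $Z^{h'-1}$, so it is controlled by $h'-1$. Also $\xi$ embeds $V/V'$ in $Z$, so $V/V'$ is controlled by $1$. This proves the claim.

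Now let $V,Y$ be as in the theorem, and put $V^*=\{\xi\in\F_q^d:\Tr\langle Y,\xi\rangle=0\}$. Then $\langle V,V^*\rangle\subseteq Z$, and $\overline{V^*}$ is the annihilator of $\overline Y$. Let $U_1,U_1^*$ be the $\F_q$-spans of $V,V^*$, and put $U_0=U_1\cap(U_1^*)^\perp$ and $U_0^*=U_1^*\cap U_1^\perp$. The spaces $U_1/U_0$ and $U_1^*/U_0^*$ are dual, of some dimension $h$, and
\[
h+\dim_{\F_q}U_0+\dim_{\F_q}U_0^*\le d.
\]
Apply the claim to the images of $V$ and $V^*$ in these quotients. In each block of $A$, add $\dim_{\F_q}U_0$ forms that are jointly injective on that block of $\overline{U_0}$, and do likewise for $U_0^*$. We obtain $m:A\to\{0,\dots,d\}$ with two properties. Some choice of $m(\sigma)$ forms per block is injective on the projection of $\overline V$ to the blocks in $A$. Some choice of $d-m(\sigma)$ forms per block is injective on the projection of $\overline{V^*}$.

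Take $J=\{(\sigma,i):i\le m(\sigma)\}$. Then (a) and (b) each hold for a nonempty Zariski open set of bases. There are only finitely many triples $(T,V,Y)$, and $GL_d(\K)^{|A|}$ is irreducible. So one choice of bases works for all of them.
\end{proof}

We fix these bases. For a coordinate $i$ in the block $\sigma$ we put $t_i=t_\sigma$. The next lemma is a uniform version of generic smoothness. It is important that the degrees $E_i$ in part (a) may be large.

\begin{lem}\label{smooth}
Let $g$ be a vector of $O(1)$ polynomials over $\K$ in $O(1)$ variables $(w,z)$, of degree $O(1)$ in $z$ and degree at most $E_i$ in $w_i$. Let $p$ be large.

(a) There is a nonzero polynomial $\Delta(w)$, of degree $O(E_i)$ in $w_i$, with the following property. At every zero $(w,z)$ of $g$ with $\Delta(w)\ne0$, each vector $\lambda$ with $\lambda\cdot\nabla_zg=0$ also satisfies $\lambda\cdot\nabla_wg=0$.

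(b) Suppose that all $E_i$ are $O(1)$. Then there are $O(1)$ polynomials $R(w,z_1)$ of degree $O(1)$ with the following property. Let $(w,z)$ be a zero of $g$ at which $dz_1$ is a linear combination of the entries of $d_zg$. Then one of the $R(w,\cdot)$ is a nonzero polynomial with $z_1$ as a root.
\end{lem}

\begin{proof}
(a) Write $g_c(z)$ for a system of the given size and $z$-degree with coefficient vector $c$, so that $g=g_{c(w)}$. Consider the statement
\[
\exists z,\lambda:\quad g_c(z)=0,\quad\lambda\cdot\nabla g_c(z)=0,\quad\lambda\cdot g_{c'}(z)\ne0.
\]
By quantifier elimination, it is equivalent in all algebraically closed fields to one quantifier-free formula $\phi(c,c')$ over $\mathbb{Z}$.

In a field of characteristic zero with a derivation $\partial$, the formula $\phi(c,\partial c)$ is always false. Indeed, $\partial$ extends to the algebraic closure, and $g_c(z)=0$ implies $g_{\partial c}(z)+\nabla g_c(z)\,\partial z=0$. By the compactness theorem, $\phi(c,\partial c)$ is also always false in fields with a derivation whose characteristic is large. Apply this to $\K(w)$ and each $\partial_i=\partial/\partial w_i$. Evaluate the polynomials occurring in $\phi$ at $(c(w),\partial_ic(w))$, for all $i$, and let $\Delta$ be the product of the nonzero results. Wherever $\Delta(w)\ne0$, each $\phi(c(w),\partial_ic(w))$ has its generic truth value, so it is false.

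(b) By quantifier elimination, the set of pairs $(w,z_1)$ coming from such zeros is a Boolean combination of $O(1)$ equations $R(w,z_1)=0$ of degree $O(1)$. For fixed $w$ it contains finitely many $z_1$, by (a) with $z_1$ as the parameter. If the conclusion failed at some pair, the set would contain $(w,z_1')$ for all but finitely many $z_1'\in\K$, a contradiction.
\end{proof}

Let $\bt=(\bt_0,\dots,\bt_{N-1})$ be independent variables. Substituting $\bt_\sigma=t^{p^\sigma}$ gives the following root bound.
\begin{equation}\label{roots}
\parbox{0.82\textwidth}{A nonzero polynomial in $\bt_B$, of degree less than $p$ in each variable, vanishes at $t_B$ for fewer than $p^b$ values $t\in\F_q$.}
\end{equation}

\begin{defn}
A set $\mathcal C\subseteq I$ is \emph{$J$-flat} if each line $\ell$ can be given a set $\mathcal R_\ell\subseteq\K[\bt]$ of $O(1)$ polynomials of degree $O(1)$, so that the following holds for every $(x,\ell)\in\mathcal C$, where $x=(t,y)$ and $\ell=(a,v)$.

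(i) The polynomials in $\mathcal R_\ell$ vanish at $(t_\sigma)$. We write $T_{\mathcal C}(x,\ell)$ for the $\F_p$-space of $\tau\in\F_q$ such that their differentials at this point annihilate $(\tau_\sigma)$.

(ii) There is a linear form $\xi$ in $y_J$ and $y_B$, not involving $y_B$ alone, such that $\xi(\tau(v'-v))=0$ whenever $(x,\ell')\in\mathcal C$, $\ell'=(a',v')$ and $\tau\in T_{\mathcal C}(x,\ell')$.
\end{defn}

\begin{prop}\label{dichotomy}
There are constants $c,C>0$ with the following property. Let $J\subseteq A\times\{1,\dots,d\}$, and let $(E_i)_{i\in J}$ be integers with
\begin{equation}\label{box}
0\le E_i\le cp,\qquad\prod_{i\in J}(E_i+1)\ge Cr_0.
\end{equation}
Then $I$ is the union of an \emph{exceptional} set of size $O(p^bq^d)$, of $O(1)$ sets that are $J$-flat, and of a \emph{thin} set. Thin means that each pencil lies in the zero set of a nonzero polynomial in $v_J$ of degree $O(E_i)$ in $v_i$.
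\end{prop}

\begin{proof}
We take $c$ small enough that \eqref{roots} applies to all the polynomials of degree $O(cp)$ below. A union of $O(1)$ thin sets is thin. We discard exceptional and thin incidences as we go.

\emph{Step 1: interpolation.} Let $D=\lfloor cp\rfloor$. Consider polynomials $G(x_B,a_J,v_J)$ of degree at most $D$ in each $x_\sigma=(t_\sigma,y_\sigma)$, $\sigma\in B$, and of degree at most $E_i$ in each of the \emph{line variables} $a_i,v_i$, $i\in J$. Let $\widetilde G(\bt_B;a,v)$ be the result of substituting $x_\sigma=(\bt_\sigma,a_\sigma+\bt_\sigma v_\sigma)$. Say that $G$ \emph{vanishes on $\ell$} if $\widetilde G(\,\cdot\,;\ell)$ is the zero polynomial. This imposes $(D+1)^b$ linear conditions. For large $C$ we have
\[
\binom{D+n}{n}^b\prod_{i\in J}(E_i+1)^2>q^d(D+1)^b,
\]
so some $G\ne0$ vanishes on all our lines.

For each line $\ell$, simplify $G$ as follows. If a line variable occurs in $G$ and all the coefficients of $G$ with respect to it vanish on $\ell$, replace $G$ by the leading coefficient, and repeat. There are $O(1)$ possible outcomes. We treat the lines with a given outcome together, and call that outcome $G$.

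Suppose that no line variable occurs in $G$. Substituting $x_\sigma=x^{p^\sigma}$ gives a nonzero polynomial in $x$, of degree less than $p^b$, that vanishes identically on these lines. Its top homogeneous part vanishes at their directions $(1,v)$. So there are at most $p^bq^{d-1}$ such lines, and we declare their incidences exceptional. From now on some line variable occurs in $G$.

\emph{Step 2: orders of vanishing.} Let $z$ be a line variable occurring in $G$. Let $m(\ell)\ge1$ be the least $m$ such that $\partial_z^mG$ does not vanish on $\ell$. It exists by Taylor's formula and the simplification above, since all degrees are less than $p$. For a point $x$ put
\[
G^x(w)=G(x_B,\ y_J-t_Jw,\ w),\qquad w\in\K^J,
\]
and let $\mu(x)$ be the least $\mu$ with $(\partial_z^\mu G)^x\ne0$.

Declare $(x,\ell)$ exceptional if $\partial_z^{m(\ell)}G$ is zero at $(x_B,a_J,v_J)$. By \eqref{roots} this affects fewer than $p^b$ points of $\ell$. For the other incidences $\mu(x)\le m(\ell)$. Those with $\mu(x)<m(\ell)$ form a thin set, because $v_J$ is then a zero of $(\partial_z^{\mu(x)}G)^x$.

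So for the remaining incidences $\mu(x)=m(\ell)$. The polynomial $G_z=\partial_z^{m(\ell)-1}G$ is therefore determined by $x$ alone, and also by $\ell$ alone. Moreover,
\begin{equation}\label{Gz}
G_z\text{ vanishes on }\ell,\qquad G_z^x=0,\qquad\partial_zG_z(x_B,a_J,v_J)\ne0.
\end{equation}
We do this for every $z$ occurring in $G$.

\emph{Step 3: relations of bounded degree.} Let $z$ be $a_i$ or $v_i$, with $i$ in the block $\sigma$. We show that, after further discards, $t_\sigma=f_\sigma(t_B)$ for a rational function $f_\sigma$ of degree $O(1)$ that depends only on $\ell$.

Let $\Phi(\bt_B)$ be the gradient of $\widetilde G_z$ at $\ell$ with respect to $a_B,v_B,a_J,v_J$. It has $e\le2Nd$ entries. Let $F\subseteq\K^e$ be the span of its coefficient vectors. The $\K(\bt_B)$-span of the derivatives of $\Phi$ of order at most $h$ grows strictly with $h$ until it becomes constant. So for $h=e$ it contains all derivatives. As the degrees are less than $p$, it then equals $F\otimes\K(\bt_B)$. Apply \eqref{roots} to a nonzero minor of size $\dim F$. Apart from exceptional incidences, $F$ is thus spanned by the vectors $\partial^\kappa\Phi(t_B)$ with $|\kappa|\le e$.

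Consider the polynomials
\[
g_\kappa(u_J,u_B)=(\partial_{\bt}^\kappa\widetilde G_z)(t_B;\ y-tu,\ u),\qquad|\kappa|\le e.
\]
They depend only on $x$, and they vanish at $u=v$. They have degree at most $2E_h$ in $u_h$ for $h\in J$. They have degree at most $e$ in $u_B$, because $\partial_{\bt_\sigma}$ acts on $G_z$ as $\partial_{t_\sigma}+v_\sigma\cdot\partial_{y_\sigma}$. If $\partial^\kappa\Phi(t_B)=(\varphi^a,\varphi^v)$, the gradient of $g_\kappa$ at $v$ is $\varphi^v-t\varphi^a$. Apply Lemma \ref{smooth}(a) with $w=u_J$. Outside a thin set we obtain
\begin{equation}\label{implication}
\varphi\in F,\quad\varphi^v_B=t_B\varphi^a_B\quad\Longrightarrow\quad\varphi^v_J=t_J\varphi^a_J.
\end{equation}

Now consider the solutions of $\varphi^v_B=\bt_B\varphi^a_B$ in $F\otimes\K(\bt_B)$. One of them is $\Phi$, whose $z$-entry is nonzero. By Cramer's rule the solution space has a basis of polynomial vectors of degree at most $e$. Choose a basis vector $\varphi$ with nonzero $z$-entry, and declare $(x,\ell)$ exceptional if that entry vanishes at $t_B$. For the remaining incidences, \eqref{implication} gives $\varphi_i^v(t_B)=t_\sigma\varphi_i^a(t_B)$, and hence $\varphi_i^a(t_B)\ne0$. We take $f_\sigma=\varphi_i^v/\varphi_i^a$.

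Let $A'$ be the set of blocks that have a line variable occurring in $G$. Carry out this step once for each $\sigma\in A'$, and let $\mathcal R_\ell$ consist of the resulting polynomials $\varphi_i^a\bt_\sigma-\varphi_i^v$.

\emph{Step 4: the linear form.} Fix one line variable $z$ occurring in $G$. Regard $Q(x;w)=G_z^x(w)$ as a polynomial in $w$ and in independent variables $x_\sigma$. It involves only $\sigma\in B\cup A'$. Substitute $x_\sigma=(\bt_\sigma,a_\sigma+\bt_\sigma v_\sigma)$, then substitute $\bt_\sigma=f_\sigma(\bt_B)$ for $\sigma\in A'$, and clear denominators. This gives a polynomial $\Psi_\ell(\bt_B,w)$ of degree $O(cp)$ in $\bt_B$. By \eqref{Gz}, $\Psi_\ell(t_B,\cdot)=0$ at every remaining incidence on $\ell$. If $\Psi_\ell\ne0$, there are fewer than $p^b$ of these, and we declare them exceptional.

Let $\mathcal C$ be what is left. Take $(x,\ell),(x,\ell')\in\mathcal C$; they have the same $Q$. Each $\tau\in T_{\mathcal C}(x,\ell')$ satisfies $\tau_\sigma=df_\sigma(\tau_B)$ for $\sigma\in A'$, where the $f_\sigma$ are those of $\ell'$. Differentiating the identity $\Psi_{\ell'}=0$ therefore gives
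\[
\sum_\sigma\tau_\sigma\,(\partial_{t_\sigma}Q+v'_\sigma\cdot\partial_{y_\sigma}Q)(x;w)=0\qquad\text{for all }w.
\]
Take $w=v_J$. Since $G_z$ vanishes on $\ell$, we have $(\partial_{t_\sigma}Q+v_\sigma\cdot\partial_{y_\sigma}Q)(x;v_J)=0$ for every $\sigma$. Subtracting, we see that $\xi=d_yQ(x;v_J)$ annihilates $\tau(v'-v)$.

The form $\xi$ involves only $y_J$ and $y_B$, and its coefficient of $y_i$ is $\partial_{a_i}G_z(x_B,a_J,v_J)$. Since $G_z^x=0$, we have $\partial_{v_i}G_z=t_i\partial_{a_i}G_z$ at this point. So the last part of \eqref{Gz} shows that one of these coefficients is nonzero. Thus $\mathcal C$ is $J$-flat.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $\beta\le1-\frac1N$]
Apply Proposition \ref{dichotomy} to every $J$ and every choice of $E_i\in\{0,1,2,4,8,\dots\}$ satisfying \eqref{box}. There are $\lessapprox1$ applications. Remove all their exceptional sets from $I_0$.

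Let $\mathcal F$ be a family of at most $2^{Nd}$ of the resulting flat sets. For an incidence lying in all of them, put $T_{\mathcal F}(x,\ell)=\bigcap_{\mathcal C\in\mathcal F}T_{\mathcal C}(x,\ell)$; for the empty family this is $\F_q$. Remove the incidence if this space has dimension less than $j$.

For given $\mathcal F$ and $\ell$, this removes $O(p^{j-1})$ incidences. To see this, write $t$ in a basis of $\F_q$ over $\F_p$, and expand the coefficients of the relevant polynomials in a basis of $\K$ over $\F_p$. We get $O(1)$ equations of degree $O(1)$ on $\F_p^N$, whose Jacobian has kernel $T_{\mathcal F}(x,\ell)$. At a removed incidence some minor of size $N-j+1$ is nonzero. Fix the other $j-1$ coordinates and apply B\'ezout's theorem.

In total we have removed $\lessapprox p^{j-1}q^d$ incidences, which is $o(|I|)$. So some point $x$ retains a pencil $P$ with $|P|\gtrsim|I|/|S|$. We pigeonhole once for each $J$, keeping $|P|\gtrapprox|I|/|S|$, so that for each $J$ one of the following holds:

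(1) $P$ lies in a single $J$-flat set;

(2) $P$ lies in the thin set of every application with this $J$.

\noindent Let $\mathcal F$ be the family of flat sets selected in (1). Let $H\subseteq\F_q^n$ be the $\F_p$-span of the vectors $\tau(1,v')$, where $(x,\ell')\in P$ has direction $v'$ and $\tau\in T_{\mathcal F}(x,\ell')$. For $v\in P$ define
\begin{gather*}
T_v=\{\tau\in\F_q:\tau(1,v)\in H\},\qquad Y_v=\{\eta-\tau v:(\tau,\eta)\in H\},\\
V_v=\{\nu\in\F_q^d:T_v\nu\subseteq Y_v\}.
\end{gather*}
Then $\dim T_v\ge j$, so Theorem \ref{linear} gives a set $J$ for each $v$. Choose $P'\subseteq P$ with $|P'|\gtrsim|P|$ on which both $J$ and $j'=\dim T_v$ are constant.

The space $Y_v$ is spanned by the vectors $\tau(v'-v)$, with $\tau,v'$ as in the definition of $H$. If (1) had been selected for this $J$, the form $\xi$ attached to $v$ would vanish on $\overline{Y_v}$, contrary to Theorem \ref{linear}(b). So (2) holds for $J$.

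Next we show that polynomials in $v_J$ of degree $O(p)$ have rank $\gtrsim|P'|$ on $P'$. The $\F_p$-linear map
\[
\F_q\to\F_q^n/H,\qquad\tau\mapsto\tau(1,u),
\]
has a matrix whose entries are affine functions of $(u_\sigma)$. Its minors of size $N-j'+1$ vanish on $P'$. At $v\in P'$ the rank is exactly $N-j'$. So a variation $\nu$ of $u$ is annihilated by the differentials of these minors exactly when $\tau\mapsto(0,\tau\nu)$ sends the kernel of the map into its image. In other words, the common kernel of the differentials is $\overline{V_v}$.

By Theorem \ref{linear}(a), we may apply Lemma \ref{smooth}(b) with $w=u_J$ and $z_1=u_i$, for each coordinate $i\notin J$ in a block of $A$. After shrinking $P'$ by a constant factor, each such $v_i$ satisfies on $P'$ a fixed equation of degree $O(1)$. Its coefficients are polynomials in $v_J$ of degree $O(1)$, and its leading coefficient does not vanish on $P'$. Let $\pi(v_J)$ be the product of these leading coefficients. For any polynomial $f(v_A)$ of degree at most $h$, the function $\pi^hf$ on $P'$ is then a combination of $O(1)$ fixed monomials, with coefficients that are polynomials in $v_J$ of degree $O(h)$.

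By Lemma \ref{separate} and the Frobenius automorphism, every function on $P'$ is a polynomial in $v^{p^b}$ of degree at most $E_0<p^{N-b}$. Expanding the exponents in base $p$ makes it a polynomial in $v_A$ of degree $O(p)$. Taking $h=O(p)$ proves the rank bound.

Finally we bound the same rank from above. Fix a graded monomial order, and call $v_J^\kappa$ standard if on $P'$ it is not a combination of smaller monomials. The rank is the number of standard monomials of degree $O(p)$. Let $v_J^\kappa$ be one of them. Its divisors are standard too, so no nonzero polynomial of degree at most $\kappa_i$ in each $v_i$ vanishes on $P'$. Let $E_i$ be the largest element of $\{0,1,2,4,\dots\}$ not exceeding $\kappa_i/C'$, where $C'$ is a large constant. Then $E_i\le cp$, and by (2) the second condition in \eqref{box} must fail. Hence $\prod_i(\kappa_i+1)\lesssim r_0$. There are $\lessapprox r_0$ such exponents $\kappa$.

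We conclude that $|I|/|S|\lessapprox r_0$. That is, $|S|\gtrapprox k(qp^b)^{d/2}\ge q^{\beta+\frac d2(1+\gamma)}$.
\end{proof}

\section{Proof of the main theorem for $\beta>1-\frac1N$}

We need to cut out a large part of a finite set by transversal equations whose degrees have nearly the least possible product. Estimates of this kind for varieties appear in the work of Chardin and Philippon \cite{CP} and of Walsh \cite{Walsh}. We prove the version we need directly.

Give each of $e=O(1)$ variables a weight in $(0,1]$. For a finite set $Y\subseteq\K^e$, let $h_Y(\lambda)$ be the rank on $Y$ of the polynomials of weighted degree at most $\lambda$. Let $\mathcal I_\lambda(Y)$ be the space of those that vanish on $Y$.

\begin{lem}\label{transversal}
Let $X\subseteq\K^e$ be nonempty, with $|X|\le q^{O(1)}$. There are sets $X''\subseteq X'\subseteq X$ with $|X''|\gtrapprox|X|$, and numbers $1\le\delta_1\le\dots\le\delta_e$, such that:

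(a) the differentials of $\mathcal I_{\delta_i}(X')$ have rank at least $i$ at every point of $X'$;

(b) $h_{X''}(1)\,\delta_1\cdots\delta_e\lesssim q^{O(\varepsilon)}|X|$.
\end{lem}

\begin{proof}
Let $\lambda_s=q^{\varepsilon s}$ for $0\le s\le s_0$, where $s_0=O(1/\varepsilon)$ and $\lambda_{s_0}\ge|X|$. For nonempty $Y\subseteq X$, let $c_s(Y)$ be the least rank of the differentials of $\mathcal I_{\lambda_s}(Y)$ at a point of $Y$. It does not decrease when $s$ grows or $Y$ shrinks, and $c_{s_0}(Y)=e$.

Put $\theta=(\log q)^{-2}$. Starting from $X$, pass to a subset of relative size at least $\theta$ whenever this increases some $c_s$. After $O(1)$ steps we stop at a set $X'$. Write $c_s=c_s(X')$. By the stopping rule,
\begin{equation}\label{stable}
\parbox{0.82\textwidth}{for every $Y\subseteq X'$ and every $s$, the differentials of $\mathcal I_{\lambda_s}(Y)$ have rank greater than $c_s$ at fewer than $\theta|X'|$ points of $Y$.}
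\end{equation}
Let $\delta_i=\min\{\lambda_s:c_s\ge i\}$. Then (a) holds, and $\prod_i\delta_i=\prod_{s<s_0}q^{\varepsilon(e-c_s)}$.

Fix a constant $m$ with $\binom{m+\omega}{\omega}\ge(3m)^{\omega-\varepsilon}$ for $0\le\omega\le e$. Suppose that $c_s=c_{s+1}=c$, that $\lambda\ge\lambda_s$, and that $(e+3)m\lambda\le\lambda_{s+1}$. We claim that every $Y\subseteq X'$ has a subset $Y'$ with $|Y\setminus Y'|\le m\theta|X'|$ and
\begin{equation}\label{growth}
h_Y(3m\lambda)\ge\binom{m+e-c}{e-c}h_{Y'}(\lambda).
\end{equation}

Let $Y_0=Y$, and let $Y_{i+1}$ consist of the points of $Y_i$ where the differentials of $\mathcal I_{\lambda_{s+1}}(Y_i)$ have rank $c$. Put $Y'=Y_m$. By \eqref{stable} it has the required size.

Given $x\in Y'$, choose $f_1,\dots,f_c\in\mathcal I_{\lambda_s}(X')$ with independent differentials at $x$. Near $x$ they define a smooth variety $Z_x$ of dimension $e-c$. Each minor of size $c+1$ of the Jacobian of $(f_1,\dots,f_c,g)$ is a derivation in $g$. These derivations are tangent to $Z_x$, they span its tangent space at $x$, and they raise the weighted degree by at most $e\lambda$. Let $g\in\mathcal I_{3m\lambda}(Y)$. By induction on $i\le m$, applying any $i$ of them to $g$ gives a polynomial that vanishes on $Y_i$. Since $m<p$, the $m$-jet of $g$ on $Z_x$ at $x$ is zero. So these jets depend only on the restriction to $Y$ of a polynomial of weighted degree at most $3m\lambda$.

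Now choose $h_{Y'}(\lambda)$ points of $Y'$ that have Lagrange polynomials $L_x$ of weighted degree at most $\lambda$. The products of $L_x^{m+1}$ with polynomials of ordinary degree at most $m$ have weighted degree at most $3m\lambda$. They realize arbitrary $m$-jets at these points, independently. This proves \eqref{growth}.

Start with $Y=X'$ in degree $\lambda_{s_0}$, and apply \eqref{growth} repeatedly, descending to degree $1$. An interval $[\lambda_s,\lambda_{s+1}]$ with $c_s=c_{s+1}$ contributes a factor $\gtrsim q^{\varepsilon(e-c_s-\varepsilon)}$. On the at most $e$ other intervals we use only the monotonicity of $h$. There are $O(\log q)$ applications, so the final set $X''$ has at least $|X'|/2$ points. Since $h_{X'}(\lambda_{s_0})\le|X|$, we get (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $\beta>1-\frac1N$]
At least $q^d/4$ lines have $k/4$ or more incidences in $I_0$. The \emph{lift} of such a line is $\{(t,a+tv,v):t\in\K\}\subseteq\K^{2d+1}$. Let $X$ consist of $q^3$ points on each of these lifts. Apply Lemma \ref{transversal}, giving $t$ and $y$ the weight $1/k$ and $v$ the weight $1$.

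Let $L$ be the set of lines whose lifts contain at least $|X''|/(2q^d)\gtrapprox q^3$ points of $X''$. Then $|L|\gtrapprox q^d$. A polynomial of weighted degree $\lambda$ has degree at most $k\lambda$ on a lift. So for $\lambda\le q$, every element of $\mathcal I_\lambda(X'')$ vanishes identically on the lifts of $L$. Polynomials that vanish on a lift have at most $2d$ independent differentials there, so we also get $\delta_{2d+1}\gtrapprox q^3/k$.

All functions on $\F_q^d$ are spanned by $O((q/k)^d)$ monomial multiples of the space of polynomials of degree at most $k/2$. Hence $\gtrapprox k^d$ monomials $v^\kappa$ with $|\kappa|\le k/2$ are independent on the directions of $L$. Comparing leading coefficients in a minor shows that the corresponding $(a+tv)^\kappa$ are independent on $L$ over $\K(t)$. So the monomials $t^hy^\kappa$ with $h\le k/2$ are independent on $X''$, and $h_{X''}(1)\gtrapprox k^{d+1}$. Lemma \ref{transversal}(b) now gives
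\begin{equation}\label{product}
\delta_1\cdots\delta_{2d}\lesssim q^{O(\varepsilon)}(q/k)^d.
\end{equation}
Let $P_x$ be the part of the pencil of $I_0$ at $x$ that belongs to $L$.

\emph{Claim.} Let $\ell\in L$, $1\le i\le d$ and $\delta=\delta_{2i-1}$. For all but $k/(8d)$ of the incidences $(x,\ell)\in I_0$, the polynomials in $v$ of degree $O(\delta)$ that vanish on $P_x$ have $i$ independent differentials at the direction of $\ell$.

If $2d^2k\delta\ge q$, then $E_0\lesssim\delta$. It is then enough to multiply a Lagrange polynomial from Lemma \ref{separate} by linear functions. So assume $2d^2k\delta<q$.

For $Q\in\mathcal I_\delta(X')$ put $\widetilde Q(t;a,v)=Q(t,a+tv,v)$. This is zero for all $t$ when $(a,v)\in L$. By Lemma \ref{transversal}(a), the vectors $\nabla_{a,v}\widetilde Q(t;\ell)$ span a subspace of $\K(t)^{2d}$ of dimension at least $2i-1$. Together with their derivatives of order at most $2d$, they span a space $F$ that is closed under $d/dt$. Choose a basis of $F$ from among these vectors and derivatives, and make it the rows of a matrix $W(t)$. Its entries have degree at most $k\delta$.

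Let $W_0$ be an invertible maximal square submatrix. The rows of the derivative of $W_0^{-1}W$ lie in $F$ and vanish in the columns of $W_0$, so they are zero. Thus $W_0^{-1}W$ has entries in $\K(t^p)$. Their least common denominator is a polynomial in $t^p$ that divides $\det W_0$. Therefore
\begin{equation}\label{frobenius}
\operatorname{adj}(W_0(t))\,W(t)=\psi(t)\,\mathcal E(t^p),
\end{equation}
where $\psi\ne0$ is a polynomial of degree at most $2dk\delta$, and $\mathcal E=(\mathcal E^a,\mathcal E^v)$ is a polynomial matrix of degree at most $2dk\delta/p$ and rank at least $2i-1$.

The ranks of $\mathcal E^v$ and $\mathcal E^v-\mathcal E^a$ add up to at least $2i-1$. So $\mathcal E^v(u)-s\mathcal E^a(u)$ has a nonzero minor $R(s,u)$ of size $i$. It has degree at most $d$ in $s$ and degree less than $q/p$ in $u$. Hence $R(u^{q/p},u)$ is a nonzero polynomial of degree less than $(d+1)q/p$. For $t_0\in\F_q$ and $u=t_0^p$ we have $u^{q/p}=t_0$. So $R(t_0,t_0^p)=0$ for only $O(q/p)$ values $t_0\in\F_q$. This is $o(k)$, because $\beta>1-\frac1N$. Also, $\psi$ has at most $k/(16d)$ zeros of order greater than $32d^2\delta$.

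Let $x=(t_0,y_0)$, with $t_0$ outside these two sets. Expand $\widetilde Q(t_0+s;a,v)=\sum_h\widetilde Q_h(a,v)s^h$. Compare Taylor coefficients in \eqref{frobenius} at the order to which $\psi$ vanishes at $t_0$. This shows that the rows of $\mathcal E(t_0^p)$ are linear combinations of gradients $\nabla\widetilde Q_h(\ell)$ with $h=O(\delta)$.

The polynomial $\widetilde Q_h(y_0-t_0v,v)$ is the coefficient of $s^h$ in $Q(t_0+s,y_0+sv,v)$. It has degree at most $\delta+h$ and vanishes on $P_x$. The span of the gradients of these polynomials, at the direction of $\ell$, contains the rows of $\mathcal E^v(t_0^p)-t_0\mathcal E^a(t_0^p)$. That matrix has rank at least $i$, which proves the claim.

Call an incidence good if the conclusion of the claim holds for all $i$. Each line of $L$ has at least $k/8$ good incidences. At a point $x$, choose generic polynomials $g_1,\dots,g_d$ that vanish on $P_x$, with $g_i$ of degree $O(\delta_{2i-1})$. Their Jacobian is invertible at every good direction. By B\'ezout's theorem and \eqref{product}, the number of good incidences at $x$ is
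\[
\lesssim\delta_1\delta_3\cdots\delta_{2d-1}\le(\delta_1\delta_2\cdots\delta_{2d})^{1/2}\lesssim q^{O(\varepsilon)}(q/k)^{d/2}.
\]
There are $\gtrapprox kq^d$ good incidences in all, so $|S|\gtrsim q^{-O(\varepsilon)}k(qk)^{d/2}$. Rescaling $\varepsilon$ completes the proof.
\end{proof}

\begin{rem}
We have not solved Problem \ref{prob} for every $N$. The first undecided degree is $N=5$, where at the critical value we obtain
\[
\frac{7n-2}{10}\le\alpha(n,5,\tfrac12)\le\frac{8n-3}{10}.
\]
Our constants also depend on $N$, so the argument says nothing about fields of fixed characteristic and growing degree.
\end{rem}

\end{document}
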